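\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}

\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title[Pinned distances below the exponent $4/3$]{Pinned distances in finite fields below the exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{finite fields, pinned distances, perpendicular bisectors, entropy, approximate groups}

\begin{document}

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, if $q$ is any odd prime power and $P\subset\F_q^2$ has at least $q^{4/3-c}$ points, then almost every $a\in P$ satisfies
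$$|\{\|a-b\|:b\in P\}|\ge(1/2-o(1))q.$$
When $q$ is not a cube, $1/2$ can be replaced by $1$. Both constants are best possible. This lowers the exponent $4/3$ of Hanson, Lund and Roche-Newton, which was the best known for non-prime $q$, even for unpinned distances.

The main ingredient is an inverse theorem: near the exponent $4/3$, the only obstruction is a vector space over a subfield of index three.
\end{abstract}

\maketitle

\section{Introduction}

A large set of points in the plane ought to contain a point from which many different distances are seen. Over a finite field\footnote{Throughout, $q$ is an odd prime power.} there are only $q$ distances available, and one asks how many points are needed before a positive proportion of them appear. For $x=(x_1,x_2)\in\F_q^2$ write $\|x\|=x_1^2+x_2^2$, and for $P\subset\F_q^2$ and a \emph{pin} $a\in\F_q^2$ put
$$\Delta_a(P):=\{\|a-b\|:b\in P\}.$$
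Hanson, Lund and Roche-Newton \cite{HLR} proved that if $|P|\ge q^{4/3}$, then $|\Delta_a(P)|\gg q$ for a positive proportion of the points $a\in P$. We lower this exponent in every finite field of odd order. Let $\kappa_q=1/2$ if $q$ is a cube, and $\kappa_q=1$ otherwise.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. If $q$ is sufficiently large and $P\subset\F_q^2$ satisfies $|P|\ge q^{4/3-c}$, then
$$|\Delta_a(P)|\ge(\kappa_q-q^{-c})\,q$$
for all but at most $q^{4/3-2c}$ points $a\in\F_q^2$.
\end{thm}

In particular, the conclusion holds for all but a proportion $q^{-c}$ of the points of $P$.

For the unpinned problem, Iosevich and Rudnev \cite{IR} obtained the exponent $3/2$, and it was reduced to $4/3$ in \cite{CEHIK,BHIPR}. Since \cite{HLR}, progress for general sets has come in prime fields. Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS} reached the exponent $5/4$ for pinned distances in $\F_p^2$. Recently Pham, Shen, Tran and Xue \cite{PSTX}, building on the Szemer\'edi--Trotter theorem of Lewko \cite{Lewko} (see also \cite{MX}), showed that more than $p$ points in $\F_p^2$ determine $\gg p/\log^2p$ unpinned distances. These arguments use incidence theorems for sets that are small in terms of the characteristic. Over arbitrary finite fields the exponent has stayed at $4/3$, with or without a pin; see the discussions in \cite{PSX,Zhang}. The closest result to ours is due to Murphy and Petridis \cite{MP2}, who proved that $|(S-S)(S-S)|>q/2$ whenever $S\subset\F_q$ has more than $q^{2/3-\delta}$ elements, for a small absolute $\delta>0$. In our language, this concerns the unpinned distances of a Cartesian product, for the form $x_1x_2$.

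The difficulty at $4/3$ is explained by an example of the kind found in \cite{MP1}. Suppose that $q$ is a cube, let $K$ be the subfield of order $q^{1/3}$, and let
$$V=K+K\alpha,\qquad\alpha\in\F_q\setminus K.$$
The group $V\times V$ has $q^{4/3}$ elements. For $x,y\in K^2$ we have
$$\|x+\alpha y\|=\|x\|+2(x\cdot y)\alpha+\|y\|\alpha^2,\qquad \|x\|\|y\|-(x\cdot y)^2=\det(x,y)^2.$$
Only $(1/2+o(1))q$ triples $(r,s,t)\in K^3$ make $rt-s^2$ a square in $K$, so $V\times V$ determines at most $(1/2+o(1))q$ distances. Thus $\kappa_q$ cannot be increased. Theorem \ref{main} is deduced from the fact that this example is essentially the only one. By a \emph{similar copy} of a set we mean its image under a map $x\mapsto\left(\begin{smallmatrix}r&-s\\s&r\end{smallmatrix}\right)x+b$ with $r^2+s^2\ne0$.

\begin{thm}\label{inverse}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for all sufficiently large $q$. Let $A,P\subset\F_q^2$ with $|A|,|P|\ge q^{4/3-\delta}$, and suppose that $|\Delta_a(P)|\le(1-q^{-\delta})q$ for every $a\in A$. Then $q$ is a cube, and some similar copy of $V\times V$ contains at least $q^{4/3-\varepsilon}$ points of $P$.
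\end{thm}

One expects $q^{1+\varepsilon}$ points to give $\gg_\varepsilon q$ pinned distances, and we do not prove this. Our constant $c$ is small and we have not computed it. For prime $q$, the exponent of \cite{MPPRS} remains the better one.

Section \ref{sec:prelim} collects the tools we need, with the elementary proofs postponed to two appendices. In section \ref{sec:rich} we study sets for which the bisector energy bound of \cite{HLR} is nearly attained. Section \ref{sec:pinned} contains the proofs of Theorems \ref{inverse} and \ref{main}.

We start, as in \cite{HLR}, from isosceles triangles and their axes of symmetry. If many pins see few distances, then for some $\lambda\in[0,1]$ there are about $q^{1+2\lambda/3}$ reflections, each mapping about $q^{-\lambda/3}|P|$ points of $P$ back into $P$. Composing pairs of reflections rules out $0<\lambda<1$. The value $\lambda=1$ is dealt with by an entropy argument for a random walk on triangles with a common circumcentre. The value $\lambda=0$ leads to an approximate group of rigid motions, and from there to a subfield. The overall plan of classifying the near-extremal cases by subfields follows \cite{MP2}. Comparing pairs of reflections with pairs of congruent segments goes back to \cite{HLR,MPPRS}, and entropy was applied to pinned distances in the real plane by Tardos and by Katz and Tardos; see \cite{KT}.

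\subsubsection*{Notation}
We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$. We always put
$$k:=q^{1/3}.$$
In section \ref{sec:rich} and in the proof of Theorem \ref{inverse} we work with a sequence of configurations along which $q\to\infty$. There $X\la Y$ means $X\le q^{o(1)}Y$, where the $o(1)$ is uniform over the points, lines and circles in question, and $X\approx Y$ means $X\la Y\la X$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Results from finite plane geometry}

Identify $\F_q^2$ with the ring $\F_q[i]:=\F_q[X]/(X^2+1)$ by $(x_1,x_2)\mapsto x_1+ix_2$. Here $i$ is the class of $X$, even if $-1$ is a square in $\F_q$. With $\bar x=x_1-ix_2$ we have $\|x\|=x\bar x$, so the units are the vectors of non-zero norm. A line is \emph{isotropic} if its direction has norm zero. There are two isotropic directions if $q\equiv1\pmod4$, and none otherwise. Hence at most $2q$ points are at distance zero from a given point.

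Let $U=\{u:\|u\|=1\}$. A \emph{motion} is a map $x\mapsto ux+b$ with \emph{multiplier} $u\in U$, and it is a \emph{rotation} if $u\neq1$. The motions form a group $G$. A \emph{mirror} is a non-isotropic line, and we use the same letter for a mirror and for the reflection in it. By a \emph{circle} we always mean a set $\{x:\|x-z\|=t\}$ with $t\ne0$. The next two lemmas are proved in Appendix \ref{appA}.

\begin{lemma}\label{geometry}
\begin{enumerate}
\item We have $|U|\le q+1$. A rotation has exactly one fixed point, its centre. A motion is determined by its values at two distinct points.
\item The reflections in the mirrors through $z$ are the maps $x\mapsto z+u\overline{(x-z)}$ with $u\in U$. A unit $v$ is parallel to the mirror if and only if $u=v/\bar v$.
\item Distinct points $x,y$ are exchanged by a mirror if and only if $\|x-y\|\neq0$. This mirror is their perpendicular bisector $B(x,y)$.
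\item Distinct points of a circle are at non-zero distance, and no three are collinear. Three non-collinear points at pairwise non-zero distances lie on a unique circle.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{modules}
Let $q$ be a cube, and let $K$ and $V$ be as in the introduction.
\begin{enumerate}
\item A $K[i]$-submodule of $\F_q[i]$ which has $k^4$ elements and contains no isotropic line is a similar copy of $V\times V$.
\item If $u\in U\setminus K[i]$, then $|(V\times V)\cap u(V\times V)|=k^2$.
\end{enumerate}
\end{lemma}

For a set $P$ and a mirror $\sigma$, define
$$w_P(\sigma):=|\{x\in P:\sigma x\in P,\ \sigma x\ne x\}|.$$
This is the number of ordered pairs of points of $P$ with bisector $\sigma$, so $\sum_\sigma w_P(\sigma)\le|P|^2$. We use the following bound on the bisector energy.

\begin{thm}[{\cite[Theorem 3]{HLR}}]\label{energy}
For every $P\subset\F_q^2$,
$$\sum_\sigma w_P(\sigma)^2\ll\frac{|P|^4}{q^2}+q|P|^2.$$
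\end{thm}

\subsection{Second moments, entropy and approximate groups}

The following standard estimate is a form of Vinh's incidence theorem \cite{Vinh}. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{variance}
For every real function $w$ on the lines of $\F_q^2$, and every $P\subset\F_q^2$,
$$\sum_{z}\Big(\sum_{\ell\ni z}w(\ell)-\frac1q\sum_\ell w(\ell)\Big)^2\le q\sum_\ell w(\ell)^2,\qquad
\sum_\ell\Big(|\ell\cap P|-\frac{|P|}q\Big)^2\le q|P|.$$
\end{lemma}

In particular, take a set of at most $D$ lines, and let $d(z)$ be the number of them through $z$. Then
\begin{equation}\label{heavy}
\sum_{d(z)>2D/q}d(z)^2\le4qD\qquad\text{and}\qquad\sum_{d(z)>2D/q}d(z)\le2q^2.
\end{equation}
The same bounds hold with the roles of points and lines exchanged.

We write $\HH$ for Shannon entropy, with logarithms to base $k$. Besides the chain rule and the fact that conditioning does not increase entropy, we need Jensen's inequality in the form
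\begin{equation}\label{gibbs}
\HH(\xi)+\EE\log_kW(\xi)\le\log_k\sum_sW(s),
\end{equation}
valid for any function $W\ge0$ that is positive on the range of $\xi$.

Next is Tao's non-commutative Balog--Szemer\'edi--Gowers theorem.

\begin{thm}[{\cite[Section 5]{Tao}}]\label{bsg}
Let $\cG$ be a finite non-empty subset of a group, let $M\ge2$, and suppose that $h_1g_1^{-1}=h_2g_2^{-1}$ has at least $|\cG|^3/M$ solutions in $\cG^4$. Then there are a group element $g_0$ and a set $H=H^{-1}$ containing the identity such that $|H^j|\le M^{O(j)}|\cG|$ for all $j\ge1$ and $|\cG\cap g_0H|\ge M^{-O(1)}|\cG|$.
\end{thm}

Finally, a large set generates its subfield quickly. This comes from a familiar sum-product argument (compare \cite{BKT,GK,LRN}), which we include in Appendix \ref{appB}.

\begin{lemma}\label{generate}
Let $D\subset\F_q$ with $|D|\ge2q^{1/4}$. Every element of the subfield generated by $D$ can be obtained from elements of $D\cup\{0,1\}$ by $O(1)$ additions, subtractions and multiplications.
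\end{lemma}

\section{Rich perpendicular bisectors}\label{sec:rich}

Call $P\subset\F_q^2$ \emph{spread} if $|P|\approx k^4$ and every isotropic line contains $\la k^{5/2}$ points of $P$. For sets of this size Theorem \ref{energy} reads
\begin{equation}\label{eleven}
\sum_\sigma w_P(\sigma)^2\la k^{11}.
\end{equation}
This would be attained by $k^{3+2\lambda}$ mirrors with $w_P(\sigma)\approx k^{4-\lambda}$. We treat $0<\lambda<1$, $\lambda=1$ and $\lambda=0$ in turn. All three cases use a bound for motions.

\begin{lemma}\label{motions}
If $P$ is spread and $Y\subset P$, then
$$\sum_{g\in G}|Y\cap g^{-1}Y|^2\la k^9|Y|.$$
In particular, the sum is $\la k^{13}$.
\end{lemma}

\begin{proof}
We count triples $(g,x,y)$ with $x,y,gx,gy\in Y$. At most $(q+1)|Y|^2\la k^7|Y|$ of them have $x=y$. Otherwise $g$ is determined by the two pairs $(x,y)$ and $(gx,gy)$, which have the same distance. Distance zero contributes $\la(k^{5/2}|Y|)^2\la k^9|Y|$.

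Let $\nu_a(t)$ be the number of points of $P$ at distance $t$ from $a$. By Cauchy--Schwarz, non-zero distances contribute at most
$$\sum_{t\ne0}\Big(\sum_{a\in Y}\nu_a(t)\Big)^2\le|Y|\sum_{a\in P}\sum_{t\neq0}\nu_a(t)^2\le|Y|\Big(|P|^2+\sum_\sigma|\sigma\cap P|\,w_P(\sigma)\Big).$$
By Lemma \ref{variance} and \eqref{eleven}, the last sum is at most
$$\frac{|P|^3}q+(q|P|)^{1/2}\Big(\sum_\sigma w_P(\sigma)^2\Big)^{1/2}\la k^9.\qedhere$$
\end{proof}

\subsection*{Bisectors of intermediate multiplicity}

\begin{prop}\label{gap}
Let $P$ be spread and fix $0<\lambda<1$. There is no set $\cM$ of $\approx k^{3+2\lambda}$ mirrors with $w_P(\sigma)\approx k^{4-\lambda}$ for all $\sigma\in\cM$.
\end{prop}

\begin{proof}
Suppose that $\cM$ is such a set. For $x\in P$ let
$$\cM_x=\{\sigma\in\cM:\sigma x\in P\setminus\{x\}\},$$
so that $\sum_x|\cM_x|\approx k^{7+\lambda}$. If $\cM_x\ne\emptyset$, let $D(x)$ be the least power of $2$ which is at least $|\cM_x|$. By pigeonholing there are $D_1,D_2$ such that, with $P_j=\{x:D(x)=D_j\}$, the set
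$$E=\{(x,\sigma):x\in P_1,\ \sigma\in\cM_x,\ \sigma x\in P_2\}$$
has size $\approx k^{7+\lambda}$. Since $|E|\le|P_j|D_j\le2\sum_x|\cM_x|$, we have
\begin{equation}\label{degrees}
|P_j|D_j\approx k^{7+\lambda}\qquad\text{and}\qquad D_j\ga k^{3+\lambda}\qquad(j=1,2).
\end{equation}
Say that a point $z$ is \emph{heavy for $x$} if it lies on more than $2D(x)/q$ mirrors of $\cM_x$.

There are at least $|E|^2/|P_1|\approx k^{7+\lambda}D_1$ triples $(x,\sigma,\sigma')$ with $(x,\sigma),(x,\sigma')\in E$. Call such a triple \emph{good} if $\sigma$ and $\sigma'$ meet in a single point $z$ which is heavy for neither $x$ nor $\sigma x$. The other triples are of three kinds.
\begin{itemize}
\item At most $q|P_1|D_1$ have $\sigma$ and $\sigma'$ parallel or equal.
\item At most $4q|P_1|D_1$ have $z$ heavy for $x$, by \eqref{heavy}.
\item At most $4q|P_2|D_1$ have $z$ heavy for $y=\sigma x$ but not for $x$. Indeed, given $y\in P_2$, there are at most $2q^2$ choices of $(z,\sigma)$ by \eqref{heavy}. These determine $x$ and leave at most $2D_1/q$ choices of $\sigma'$.
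\end{itemize}
Each count is $\la k^7D_1$. As $\lambda>0$, the number of good triples is therefore $\ga k^{7+\lambda}D_1\ga k^{10+2\lambda}$. By Cauchy--Schwarz there are
$$\ga k^{20+4\lambda}/|\cM|^2\approx k^{14}$$
quadruples $(x,x',\sigma,\sigma')$ for which both $(x,\sigma,\sigma')$ and $(x',\sigma,\sigma')$ are good.

Send such a quadruple to $(g,y,y')=(\sigma'\sigma,\sigma x,\sigma x')$. Then $y,y'\in P_2\cap g^{-1}P_2$, and $g$ is a rotation with centre $z$. Given $(g,y,y')$, the mirror $\sigma$ belongs to $\cM_y$ and passes through $z$, which is not heavy for $y$. So there are at most $2D_2/q$ choices of $\sigma$, and each determines the quadruple. Lemma \ref{motions} and \eqref{degrees} now give
$$k^{14}\la k^9|P_2|D_2/q\approx k^{13+\lambda},$$
which is false for $\lambda<1$.
\end{proof}

\subsection*{Triangles with few bisectors}

When $\lambda=1$, about $k^5$ mirrors account for about $|P|^2$ pairs of points. We show that they cannot also account for about $|P|^3$ triangles.

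\begin{prop}\label{triangles}
Let $P$ be spread and let $\cL$ be a set of $\la k^5$ mirrors. Join two distinct points of $P$ if they are exchanged by a mirror of $\cL$. The resulting graph cannot contain $\ga k^{12}$ triangles.
\end{prop}

\begin{proof}
Suppose that it does, and regard its triangles as ordered triples $(x_1,x_2,x_3)$.

\smallskip\noindent\emph{Step 1: pruning.}
Discard the $\la k^{11}$ collinear triples. Each remaining triple has a circumcircle $\gamma$, whose centre we call $z$.

Next discard the triples with $|\gamma\cap P|>2|P|/q+1$. For fixed $x_1$, the mirrors $B(x_1,x)$ with $x\in P$ and $\|x-x_1\|\neq0$ are distinct, and $|\gamma\cap P|-1$ of them pass through $z$. So by \eqref{heavy} we lose at most $4q|P|^2\approx k^{11}$ triples.

Then discard the triples for which one of the lines $zx_j$ contains more than $2|P|/q$ points of $P$. By the dual form of \eqref{heavy}, there are at most $2q^3$ such pairs $(z,x_j)$. Each belongs to $\la k^2$ remaining triples, so again we lose $\la k^{11}$.

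For a circle $\gamma$ with centre $z$, let $E(\gamma)$ be the number of solutions of
$$(y_1-z)(y_2-z)=(y_3-z)(y_4-z),\qquad y_1,\dots,y_4\in\gamma\cap P.$$
There are $O(|\gamma\cap P|^2)$ solutions with a repeated point. A solution in distinct points determines $\gamma$, and satisfies $B(y_1,y_2)=B(y_3,y_4)$ by Lemma \ref{geometry}. Summing over the circles with $|\gamma\cap P|\le2|P|/q+1$, and using \eqref{eleven}, we get $\sum E(\gamma)\la k^{11}$. Each of these circles carries $\la k^3$ triples. Hence, for a suitable $M\approx1$, at most half of the remaining triples have $E(\gamma)>Mk^2$. Discard these too.

Call a circle \emph{admissible} if $|\gamma\cap P|\le2|P|/q+1$ and $E(\gamma)\le Mk^2$. We are left with a set $\cT$ of $\approx k^{12}$ triples, closed under permuting the vertices, all of whose circumcircles are admissible. Let $T=(x_1,x_2,x_3)$ be uniformly distributed on $\cT$, with circumcircle $\gamma$ and centre $z$. Then
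\begin{equation}\label{basic}
\HH(T)=12+o(1),\qquad\HH(x_j\mid\gamma)\le1+o(1),\qquad\HH(\gamma)=9+o(1).
\end{equation}
The lower bound on $\HH(\gamma)$ follows from the first two estimates, and the upper bound holds because there are at most $q^3$ circles.

\smallskip\noindent\emph{Step 2: similarities between concentric circles.}

\begin{claim}
Let $f$ be a random unit, jointly distributed with $T$. Suppose that the map $x\mapsto z+f(x-z)$ always takes $\gamma$ to an admissible circle, and that for some fixed $j$ it always takes $x_j$ into $P$. If $\HH(x_j\mid\gamma,f)\ge1-o(1)$, then
$$\HH(f\mid\gamma)\le2+o(1)\qquad\text{and}\qquad\HH(f\mid\gamma,\|f\|)=o(1).$$
\end{claim}

For an admissible circle $\gamma$ with centre $z$ and a unit $f$, put
$$R=R(\gamma,f)=|\{x\in\gamma\cap P:z+f(x-z)\in P\}|.$$
The hypothesis gives $\EE\log_kR\ge1-o(1)$.

Summing over all such $\gamma$ and $f$, we have $\sum R\le q^2|P|^2\approx k^{14}$. Now let $x\ne x^*$ both be counted by $R(\gamma,f)$. Let $g$ be the rotation about $z$ with $gx=x^*$, and put $y=z+f(x-z)$. Then $x,y\in P\cap g^{-1}P$, and $(g,x,y)$ determines $(\gamma,f,x,x^*)$. So $\sum R(R-1)\la k^{13}$ by Lemma \ref{motions}. As $R\la k$, it follows that $\sum R^3\la k^{14}$. Inequality \eqref{gibbs} with $W=R^3$ gives $\HH(\gamma,f)\le11+o(1)$, and the first assertion follows from \eqref{basic}.

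If $\gamma$ and $\|f\|$ are fixed, then so is the image circle $\gamma^*$. Let $r_\gamma(u)$ count the pairs $x,x^*\in\gamma\cap P$ with $x^*-z=u(x-z)$, so that $\sum_ur_\gamma(u)^2=E(\gamma)$. Summing over the units $f$ of the given norm,
$$\sum_fR(\gamma,f)^2=\sum_{u\in U}r_\gamma(u)r_{\gamma^*}(u)\le\big(E(\gamma)E(\gamma^*)\big)^{1/2}\la k^2.$$
Applying \eqref{gibbs} with $W=R^2$, conditionally on $(\gamma,\|f\|)$, proves the second assertion.

\smallskip\noindent\emph{Step 3: a walk on triangles.}
Given $T$, choose $T'=(x_1',x_2',x_3')$ uniformly among the triples of $\cT$ with
$$B(x_1',x_2')=B(x_1,x_2)\quad\text{and}\quad B(x_1',x_3')=B(x_1,x_3).$$
Given $T$ and $T'$, choose $T''$ uniformly among the triples of $\cT$ with
$$B(x_2'',x_1'')=B(x_2',x_1')\quad\text{and}\quad B(x_2'',x_3'')=B(x_2',x_3').$$
All three triples are uniformly distributed on $\cT$, and their circumcircles $\gamma,\gamma',\gamma''$ have the same centre $z$. A pair of mirrors from $\cL$ has entropy at most $10+o(1)$, so
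\begin{equation}\label{steps}
\HH(T'\mid T)\ge2-o(1),\qquad\HH(T''\mid T,T')\ge2-o(1).
\end{equation}

Write $v_j=x_j-z$, and similarly $v_j'$ and $v_j''$. The reflection exchanging $x_1$ and $x_j$ is $x\mapsto z+(v_j/\bar v_1)\overline{(x-z)}$. Hence, with $d=v_1'/v_1$ and $e=v_2''/v_2'$,
$$(v_1',v_2',v_3')=(dv_1,\bar dv_2,\bar dv_3),\qquad(v_1'',v_2'',v_3'')=(\bar ev_1',ev_2',\bar ev_3').$$

Let $g$ be the rotation about $z$ with $gx_2=x_3$. Then also $gx_2'=x_3'$, so $\HH(g,x_2,x_2')\le13+o(1)$ by Lemma \ref{motions}. The triple $(g,x_2,x_2')$ determines $\gamma$ and $d$. Together with $x_1$ it determines $(T,T')$, whose entropy is at least $14-o(1)$. Therefore
$$\HH(x_1\mid\gamma,d)\ge\HH(x_1\mid g,x_2,x_2')\ge1-o(1),$$
and the Claim gives $\HH(d\mid\gamma)\le2+o(1)$. By symmetry, $\HH(e\mid\gamma')\le2+o(1)$. Since $(\gamma,d)$ determines $\gamma'$, we obtain $\HH(\gamma,d,e)\le13+o(1)$.

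On the other hand, $\HH(T,d,e)=\HH(T,T',T'')\ge16-o(1)$. So $\HH(T\mid\gamma,d,e)\ge3-o(1)$, and \eqref{basic} forces
$$\HH(x_j\mid\gamma,d,e)\ge1-o(1)\qquad(j=1,2,3).$$
The Claim therefore applies to $f_1=d\bar e=v_1''/v_1$ and to $f_3=\bar d\bar e=v_3''/v_3$. As $\|f_1\|=\|f_3\|$, it yields
\begin{equation}\label{upper}
\HH(f_1,f_3\mid\gamma)\le\HH(f_1\mid\gamma)+\HH(f_3\mid\gamma,\|f_3\|)\le2+o(1).
\end{equation}

To contradict this, note that $f_1/f_3=d/\bar d$, and that this ratio determines $d$ up to a factor in $\F_q^*$. So $T$ and $d/\bar d$ determine the line $zx_1'$, which contains $\la k$ points of $P$. Since $T$ and $x_1'$ determine $T'$, we have $\HH(T'\mid T,d/\bar d)\le1+o(1)$. By \eqref{steps}, $\HH(d/\bar d\mid T)\ge1-o(1)$. Moreover $(T,T',f_1)$ determines $T''$. Hence
$$\HH(f_1,f_3\mid\gamma)\ge\HH(d/\bar d\mid T)+\HH(f_1\mid T,T')\ge3-o(1),$$
contrary to \eqref{upper}.
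\end{proof}

\subsection*{Bisectors of nearly maximal multiplicity}

\begin{prop}\label{subfield}
Let $P$ be spread and let $|A|\approx k^4$. Suppose that there is a set $\cM$ of $\approx k^3$ mirrors, each satisfying $w_P(\sigma)\approx k^4$ and $|\sigma\cap A|\approx k^2$. Then, once $q$ is large, $q$ is a cube and a similar copy of $V\times V$ contains $\approx k^4$ points of $P$.
\end{prop}

\begin{proof}
We twice use the following consequence of Cauchy--Schwarz. Given $N\ge4\beta^{-2}$ subsets of $P$ of density at least $\beta$, at least $\beta^2N^2/4$ ordered pairs of distinct indices give an intersection of density at least $\beta^2/2$.

\smallskip\noindent\emph{Step 1: an approximate group.}
Let $d(a)$ be the number of mirrors of $\cM$ through $a\in A$. Then $\sum_ad(a)\approx k^5$, and the points with $d(a)<k^{1/2}$ contribute only $\la k^{9/2}$. For any other $a$, apply the fact above to the sets $P\cap\sigma P$ with $a\in\sigma\in\cM$. We find a mirror $\sigma$ through $a$, and $\ga d(a)$ further mirrors $\sigma'$ through $a$, with $|P\cap\sigma P\cap\sigma'P|\approx k^4$. The products $\sigma'\sigma$ are distinct rotations with centre $a$. Taking all $a$ together, we obtain a set $\cG\subset G$ with
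$$|\cG|\ga k^5,\qquad|P\cap g^{-1}P|\approx k^4\quad(g\in\cG).$$
By Lemma \ref{motions}, $|\cG|\approx k^5$.

Now apply the same fact to the sets $P\cap g^{-1}P$. For $\approx k^{10}$ pairs $(g,h)\in\cG^2$, the motion $hg^{-1}$ takes $\approx k^4$ points of $P$ into $P$. By Lemma \ref{motions} there are $\la k^5$ such motions, so $h_1g_1^{-1}=h_2g_2^{-1}$ has $\ga k^{15}$ solutions in $\cG^4$. Theorem \ref{bsg} gives $g_0\in G$ and a symmetric set $H$ containing the identity, with $|\cG\cap g_0H|\approx k^5$ and $|H^j|\approx k^5$ for each fixed $j$.

Let $\Theta\subset U$ be the set of multipliers of elements of $H$. Let $Y_j$ be the set of $b$ for which the translation $x\mapsto x+b$ lies in $H^j$, and put $Y=Y_2$. We have $|H|\le|\Theta||Y|$ and $|\Theta||Y_j|\le|H^{j+1}|$, so
\begin{equation}\label{sizes}
|Y_j|\approx|Y|\approx k^5/|\Theta|\qquad\text{for each fixed }j\ge2.
\end{equation}
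Also $Y_j\pm Y_{j'}\subset Y_{j+j'}$, and conjugation shows that $\theta Y_j\subset Y_{j+2}$ for $\theta\in\Theta$.

Some multiplier is shared by $\ga|Y|$ elements of $\cG\cap g_0H$. If $g_1$ is one of them, they all have the form $x\mapsto g_1(x+b)$ with $b\in Y$. Each takes $\approx|P|$ points of $P$ into $P$. Averaging over $x\in P$ gives a motion $\varphi$, of the form $b\mapsto g_1(x+b)$, with
\begin{equation}\label{dense}
|P\cap\varphi(Y)|\approx|Y|.
\end{equation}
In particular $|Y|\la k^4$, and so $|\Theta|\ga k$.

\smallskip\noindent\emph{Step 2: a subfield.}
Let $D=\{\theta+\bar\theta:\theta\in\Theta\}\subset\F_q$, and let $K$ be the subfield generated by $D$. The trace $\theta+\bar\theta$ determines $\theta\in U$ up to conjugation, so
$$|K|\ge|D|\ge|\Theta|/2\ga k.$$
Hence $[\F_q:K]\le3$ for large $q$.

Since $\bar\theta=\theta^{-1}\in\Theta$, we have $sY_j\subset Y_{6j}$ for all $s\in D$ and $j\ge1$. Suppose that $sY_j\subset Y_{mj}$ and $s'Y_j\subset Y_{m'j}$ for all $j$. Then $(s\pm s')Y_j\subset Y_{(m+m')j}$ and $ss'Y_j\subset Y_{mm'j}$. So Lemma \ref{generate} gives an absolute constant $m$ such that $sY\subset Y_m$ for every $s\in K$.

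Let $\Lambda$ be the $K$-linear span of $Y$. It is spanned by at most six elements of $Y$, so $\Lambda\subset Y_{6m}$. For $\theta\in\Theta$, the $K$-space $\Lambda+\theta\Lambda$ lies in $Y_{12m+2}$. By \eqref{sizes}, both spaces have size $\approx|Y|$. Since $|K|\ga k$, they are equal for large $q$. Thus $\theta\Lambda=\Lambda$ for all $\theta\in\Theta$, and by \eqref{sizes} and \eqref{dense},
\begin{equation}\label{range}
|P\cap\varphi(\Lambda)|\approx|\Lambda|,\qquad k^5/|K|\la|\Lambda|\la k^4.
\end{equation}

\smallskip\noindent\emph{Step 3: the index is three.}
Fix $\theta\in\Theta\setminus\{\pm1\}$, and recall that $|\Lambda|$ is a power of $|K|$.

If $K=\F_q$, then \eqref{range} shows that $\Lambda$ is a line. It is isotropic, because $\theta v\in\F_qv$ for a unit $v$ would force $\theta=\pm1$. So $P$ has $\approx k^3$ points on an isotropic line, which is impossible for a spread set.

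If $|K|=k^{3/2}$, then $k^{7/2}\la|\Lambda|\la k^4$, and no power of $|K|$ lies in this range.

Therefore $q$ is a cube, $|K|=k$ and $|\Lambda|=k^4$. Write $\theta=\theta_1+i\theta_2$. Then $\theta_1\in K$ and $\theta_2^2=1-\theta_1^2\in K\setminus\{0\}$. As $[\F_q:K]$ is odd, $\theta_2\in K$. Hence $\Lambda$ is a $K[i]$-module. If it contained an isotropic line, then $\varphi(\Lambda)$ would be a union of $k$ isotropic lines and would contain $\la k^{7/2}$ points of $P$, contrary to \eqref{range}. By Lemma \ref{modules}, $\varphi(\Lambda)$ is a similar copy of $V\times V$.
\end{proof}

\section{Application to pinned distances}\label{sec:pinned}

Let $X\subset\F_q^2$ with $|X|\ge2q$, and let $a$ be a pin. At least $|X|-2q$ points of $X$ lie on circles about $a$. Any two distinct points on one such circle are exchanged by a mirror through $a$. So Cauchy--Schwarz gives
\begin{equation}\label{cs}
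(|X|-2q)^2\le|\Delta_a(X)|\Big(|X|+\sum_{\sigma\ni a}w_X(\sigma)\Big).
\end{equation}

\subsection*{The inverse theorem}

\begin{proof}[Proof of Theorem \ref{inverse}]
If the theorem fails for some $\varepsilon>0$, there is a sequence of counterexamples with $\delta\to0$ and $q\to\infty$. Passing to subsets, we may assume that $|A|\approx|P|\approx k^4$. Put $\eta=q^{-\delta}\approx1$, so that
$$|\Delta_a(P)|\le(1-\eta)q\qquad(a\in A).$$
This property is inherited by every subset of $P$. It suffices to show that, along a subsequence, $q$ is a cube and a similar copy of $V\times V$ contains $\approx k^4$ points of $P$. We pass to subsequences freely.

Let $\cL$ be the set of mirrors with $|\sigma\cap A|\ge(1+\eta/2)|A|/q$. For these mirrors $|\sigma\cap A|-|A|/q\ge(\eta/3)|\sigma\cap A|$, so Lemma \ref{variance} gives
\begin{equation}\label{seven}
\sum_{\sigma\in\cL}|\sigma\cap A|^2\la k^7,\qquad|\cL|\la k^5.
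\end{equation}

\begin{claim}
Let $X\subset P$ with $|X|\approx k^4$. Along a subsequence, there are a fixed $\lambda\in[0,1]$ and a set $\cM\subset\cL$ such that
$$|\cM|\approx k^{3+2\lambda},\qquad|\sigma\cap A|\approx k^{2-\lambda}\quad\text{and}\quad w_X(\sigma)\approx k^{4-\lambda}\quad(\sigma\in\cM).$$
\end{claim}

Since $q/|X|\approx k^{-1}$ and $\eta\approx1$, summing the consequence of \eqref{cs} over $a\in A$ shows that, for large $q$,
$$\sum_\sigma|\sigma\cap A|\,w_X(\sigma)\ge(1+3\eta/4)\frac{|A||X|^2}q.$$
Mirrors outside $\cL$ contribute at most $(1+\eta/2)|A||X|^2/q$, so those in $\cL$ contribute $\ga k^9$. By dyadic pigeonholing there are $\cM\subset\cL$ and numbers $I,W$ such that $I\le|\sigma\cap A|<2I$ and $W\le w_X(\sigma)<2W$ on $\cM$, and
$$|\cM|IW\ga k^9.$$
By \eqref{seven} and Theorem \ref{energy}, we also have $|\cM|I^2\la k^7$ and $|\cM|W^2\la k^{11}$. The product of these two bounds is the square of the previous one, so all three hold with $\approx$. Thus $W\approx k^2I$ and $|\cM|\approx k^7/I^2$. Finally $I\ga k$ and $W\la k^4$, so $I\approx k^{2-\lambda}$ along a subsequence, for some $\lambda\in[0,1]$. This proves the Claim.

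Next we reduce to the case that $P$ is spread. There is nothing to do if $q\equiv3\pmod4$. Otherwise, choose $X\subset P$ with $|X|\approx k^4$, and numbers $h_1,h_2$, such that for every $x\in X$ the line through $x$ in the $j$th isotropic direction contains between $h_j$ and $2h_j$ points of $P$. Then $X$ is covered by at most $|P|/h_j$ lines in that direction. A reflection exchanges the two isotropic directions, so
$$w_X(\sigma)\le|X\cap\sigma X|\le(|P|/h_j)^2$$
for every mirror $\sigma$. By the Claim, some mirror has $w_X(\sigma)\ga k^3$. Hence $h_1,h_2\la k^{5/2}$, and we may replace $P$ by the spread set $X$.

Now every subset of $P$ of size $\approx k^4$ is spread. So whenever we apply the Claim, Proposition \ref{gap} shows that $\lambda\in\{0,1\}$. If we ever obtain $\lambda=0$, then Proposition \ref{subfield} completes the proof. Suppose that we always obtain $\lambda=1$, and consider the graph on $P$ defined by $\cL$ as in Proposition \ref{triangles}. When $\lambda=1$, the set $X$ spans $\approx k^5\cdot k^3=k^8$ edges of this graph.

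Taking $X=P$, we see that there are $\approx k^4$ vertices of degree $\approx k^4$. Among them choose one whose neighbourhood spans the fewest edges, and take $X$ to be this neighbourhood. It too spans $\approx k^8$ edges. So the graph contains $\ga k^{12}$ triangles, which contradicts Proposition \ref{triangles} and \eqref{seven}.
\end{proof}

\subsection*{Subsets of $V\times V$}

It remains to count the pinned distances of the exceptional sets.

\begin{lemma}\label{exceptional}
Let $q$ be a cube, and let $X\subset V\times V$ with $|X|\ge k^{4-1/8}$. Then $|\Delta_a(X)|\ge(1/2-O(k^{-1/8}))q$ for all but $O(k^{7/2})$ points $a\in\F_q^2$.
\end{lemma}

\begin{proof}
We may assume that $q$ is large. Put $\Lambda=V\times V$, $N=|X|$, $\mu=N^2/q$ and $\tau=k^{-1/8}$, and note that $N\le\tau\mu$. Call a mirror \emph{special} if it is parallel to a non-zero vector of $K^2$. Write
$$\sum_{\sigma\ni a}w_X(\sigma)=S(a)+S'(a),$$
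where $S(a)$ is the contribution of the special mirrors. By \eqref{cs}, it is enough to show that $S(a)$ and $S'(a)$ are each at most $(1+O(\tau))\mu$, outside a set of $O(k^{7/2})$ points.

A non-special mirror acts by $x\mapsto u\bar x+b$ with $u\notin K[i]$. Indeed, if $u\in K[i]$, then the mirror is parallel to $1+u$, or to $i$ when $u=-1$. Since $\bar\Lambda=\Lambda$, Lemma \ref{modules} gives $w_X(\sigma)\le|\Lambda\cap u\Lambda|=k^2$. So the non-special mirrors satisfy $\sum w_X(\sigma)\le N^2$ and $\sum w_X(\sigma)^2\le k^2N^2$. By Lemma \ref{variance}, the number of $a$ with $S'(a)>(1+\tau)\mu$ is at most
$$\frac{qk^2N^2}{\tau^2\mu^2}=\frac{k^{11}}{\tau^2N^2}\le k^{7/2}.$$

Let $v$ run over representatives of the $k+1$ directions of $K^2$, and put $\pi_v(x)=\det(x,v)$. For $v\ne v'$, the map $(\pi_v,\pi_{v'})$ is a bijection of $\F_q^2$ which takes $\Lambda$ onto $V\times V$. A special mirror with $w_X(\sigma)>0$ contains the midpoint of two points of $\Lambda$, so it has the form $\{\pi_v=s\}$ with $s\in V$. Two such mirrors can meet only in $\Lambda$. Hence $S(a)\le N$ for $a\notin\Lambda$.

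Now let $a$ be uniformly distributed on $\Lambda$. The variables $\pi_v(a)$ are uniform on $V$ and pairwise independent. We have $S=\sum_vf_v$, where $f_v(a)$ is the value of $w_X$ on the line through $a$ in direction $v$, taken to be zero if that line is isotropic. Put $\rho=N/k^4$ and $g_v=\EE(1_X-\rho\mid\pi_v)$. Points exchanged by a mirror in direction $v$ differ by a multiple of $iv$, so
$$\EE f_v\le k^{-2}\,|\{(x,y)\in X^2:\pi_{iv}(x)=\pi_{iv}(y)\}|=k^4(\rho^2+\EE g_{iv}^2).$$
The $g_v$ are the projections of $1_X-\rho$ onto mutually orthogonal subspaces, so $\sum_v\EE g_v^2\le\rho$. Therefore
$$\EE S\le k^4\big((k+1)\rho^2+\rho\big)=(1+1/k)\mu+N\le(1+2\tau)\mu.$$
By pairwise independence, the variance of $S$ is at most $\sum_v\EE f_v^2\le N\,\EE S\ll N\mu$. Chebyshev's inequality shows that the number of $a\in\Lambda$ with $S(a)>(1+3\tau)\mu$ is
$$\ll\frac{k^4N}{\tau^2\mu}=\frac{k^7}{\tau^2N}\le k^{7/2}.\qedhere$$
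\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta$ be given by Theorem \ref{inverse} with $\varepsilon=1/24$, and put $c=\min(\delta/2,1/25)$. Let $A$ be the set of $a\in\F_q^2$ with $|\Delta_a(P)|<(\kappa_q-q^{-c})q$, and suppose that $|A|>q^{4/3-2c}$. By Theorem \ref{inverse}, $q$ is a cube, so $\kappa_q=1/2$, and $P$ has at least $q^{4/3-1/24}=k^{4-1/8}$ points in a similar copy of $V\times V$.

A similarity multiplies all distances by the same non-zero constant, so Lemma \ref{exceptional} applies to these points. Since $k^{-1/8}=q^{-1/24}=o(q^{-c})$, it gives $|A|\ll k^{7/2}=q^{7/6}$. For large $q$ this is a contradiction.
\end{proof}

\appendix

\section{Facts from finite plane geometry}\label{appA}

If $q\equiv3\pmod4$, then $\F_q[i]$ is a field and $|U|=q+1$. If $q\equiv1\pmod4$, choose $\iota\in\F_q$ with $\iota^2=-1$. The map $x_1+ix_2\mapsto(x_1+\iota x_2,x_1-\iota x_2)$ identifies $\F_q[i]$ with the product ring $\F_q\times\F_q$. In these \emph{split coordinates} conjugation exchanges the factors, $\|(s,t)\|=st$, and $U=\{(s,s^{-1}):s\ne0\}$. The isotropic lines are those parallel to the axes.

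\begin{proof}[Proof of Lemma \ref{geometry}]
In both cases, $u-u'$ is a unit whenever $u,u'\in U$ are distinct. This gives (1).

Every $u\in U$ has the form $v/\bar v$ for a unit $v$: take $v=1+u$, or $v=i$ if $u=-1$. The unit $v$ is unique up to a factor in $\F_q^*$. The map $x\mapsto(v/\bar v)\bar x$ fixes $v$ and negates the perpendicular vector $iv$, so it is the reflection in $\F_qv$. Translating gives (2). This description also shows that a reflection exchanges distinct points $x,y$ precisely when its mirror passes through their midpoint and is perpendicular to $x-y$. That line is non-isotropic exactly when $\|x-y\|\ne0$, which proves (3).

A circle is a non-degenerate conic, so it has no three collinear points. In split coordinates it is a translate of a hyperbola $st=r\neq0$, so two of its points differ in both coordinates. For three non-collinear points, two of the bisectors meet in a single point $z$, which is the only point equidistant from all three. If the common distance were zero, two of the points would lie on the same isotropic line through $z$. This proves (4).
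\end{proof}

\begin{proof}[Proof of Lemma \ref{modules}]
Let $L'/L$ be a cubic extension of finite fields. Every two-dimensional $L$-subspace of $L'$ is the kernel of a map $x\mapsto\operatorname{Tr}(sx)$ with $s\neq0$, so any two of them are multiples of each other. Such a subspace is not invariant under multiplication by any $s\notin L$, since it would then be a vector space over $L'$. So it meets its multiple by $s$ in exactly $|L|$ points.

If $q\equiv3\pmod4$, apply these remarks to $L=K[i]$ and $L'=\F_q[i]$, noting that $V\times V=K[i]+K[i]\alpha$.

If $q\equiv1\pmod4$, then $\iota\in K$, because $[\F_q:K]$ is odd. In split coordinates $K[i]$ becomes $K\times K$, and $V\times V$ is unchanged. A $K[i]$-submodule is a product $V_1\times V_2$ of $K$-subspaces of $\F_q$. Under the hypotheses of (1) neither factor is $\F_q$, so both have dimension two. In (2) we have $u=(s,s^{-1})$ with $s\notin K$. Both parts now follow by applying the remarks to $L=K$ and $L'=\F_q$ in each coordinate.
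\end{proof}

\section{Proofs of Lemmas \ref{variance} and \ref{generate}}\label{appB}

\begin{proof}[Proof of Lemma \ref{variance}]
Consider the functions $1_\ell-1/q$ on $\F_q^2$. The inner product of two of them is $q-1$ if the lines are equal, $-1$ if they are distinct and parallel, and $0$ otherwise. So their Gram matrix is block diagonal, with blocks $qI-J$, where $J$ is the all-ones matrix. Its norm is $q$. Hence the matrix with entries $1_\ell(z)-1/q$ and its transpose both have norm $q^{1/2}$, and this gives the two inequalities.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generate}]
Let $K$ be the subfield generated by $D$, and let $D\cup\{0,1\}\subset S\subset K$. We show that $O(1)$ ring operations on elements of $S$ produce a set of size at least $\frac12\min(|S|^2,|K|)$. Put
$$R=\Big\{\frac{s_1-s_2}{s_3-s_4}:s_1,\dots,s_4\in S,\ s_3\ne s_4\Big\}.$$

Suppose first that some $\xi$ of the form $r+1$ or $sr$, with $r\in R$ and $s\in S$, lies outside $R$. Then $|S+\xi S|=|S|^2$.

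Otherwise $R+1=R$, and $sR=R$ for all non-zero $s\in S$. The additive group $\{\xi:R+\xi=R\}$ then contains $1$ and is closed under multiplication by $S$. So it contains $K$, and $R=K$. By averaging, there is $\xi\in R$ for which $s_1+\xi s_2=s_3+\xi s_4$ has at most $|S|^2+|S|^4/|K|$ solutions in $S$. By Cauchy--Schwarz, $|S+\xi S|\ge\frac12\min(|S|^2,|K|)$.

In either case $\xi=\beta/\beta'$, where $\beta$ and $\beta'$ are obtained from $S$ by $O(1)$ ring operations. The set $\beta'S+\beta S$ is as required.

Start from $D\cup\{0,1\}$ and apply this step at most twice, adding the new elements to $S$ each time. Since $|D|\ge2q^{1/4}$, we reach a set $S\subset K$ with $|S|\ge|K|/2$. As $|K|$ is odd, the inequality is strict, and so $S+S=K$.
\end{proof}

\end{document}
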